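\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{ex}[theorem]{Example}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathcal H}
\newcommand{\OO}{\mathcal O}
\newcommand{\A}{\mathcal A}
\newcommand{\ba}{\mathbf a}
\newcommand{\pt}{\mathrm{pt}}

\title{\bf A Closed Formula for the Family Gromov-Witten Invariants of Elliptic Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We compute the family Gromov-Witten invariants of minimal elliptic surfaces of Kodaira dimension one with $\chi(\OO)\ge 2$, with point constraints and in every genus, for all classes that are primitive modulo the fiber. The generating functions are explicit products of Eisenstein series and powers of the discriminant. They extend the Yau-Zaslow and Bryan-Leung formulas to classes of arbitrary canonical degree, with no bound on the number of nodes.
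\end{abstract}

\bigskip

On a K\"ahler surface with $p_g\ge 1$, most curves disappear when the almost complex structure is perturbed, so the ordinary GW invariants do not see them. Lee \cite{L1} repaired this by letting the almost complex structure move in a family indexed by the space $\HH$ of real parts of holomorphic 2-forms. His family invariants are virtual counts of connected genus $g$ curves in a class $A$ through $r$ points, where
\begin{equation}\label{genus}
g\ =\ K\cdot A+1-p_g+r .
\end{equation}
The purpose was to solve the enumerative problem on such surfaces, and to test the formulas proposed in \cite{V,YZ,G}.

Closed formulas are known in three situations. The first is $K=0$. Primitive classes on K3 and abelian surfaces were treated by Bryan and Leung \cite{BL1,BL2}; for other classes see \cite{KMPS,OP}. The second is that of the elliptic surfaces $E(n)$ and classes that meet the fiber once \cite{L2}. All curves in those classes consist of a section and fibers. In the third, $A$ is sufficiently ample relative to the number of nodes. The invariants are then Severi degrees \cite{KT} and are given by G\"ottsche's formula \cite{T,KST}. On an elliptic surface the very ampleness of $A$ is bounded by its degree on a fiber, so this last case covers only boundedly many nodes, however large $A^2$ is. To our knowledge no formula has been proposed for multisections beyond that range. We prove one here.

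\medskip

Throughout, $X\to B$ is a minimal elliptic surface of Kodaira dimension 1 with $n=\chi(\OO_X)\ge2$. The base has genus $h$, the fiber class is $F$, and the multiple fibers, if any, have multiplicities $m_1,\dots,m_\nu$. Thus $p_g=n+h-1$, and numerically
\[
K\ \equiv\ \Big(n+2h-2+\sum_i\big(1-\tfrac1{m_i}\big)\Big)F .
\]
Call $A\in H_2(X,\Z)$ \emph{$F$-primitive} if it is primitive modulo torsion and rational multiples of $F$. Equivalently, $A\cdot T=1$ for some integral class $T$ with $T\cdot F=0$. When $d=A\cdot F>0$, put
\[
N_r(A)\ =\ \frac1{|\mathrm{Tors}|}\sum_{\tau\in \mathrm{Tors}} GW^{\HH}_{g,r}(X,A+\tau)(\pt^r),
\]
with $g$ as in (\ref{genus}). Here $\mathrm{Tors}$ is the torsion subgroup of $H_2(X,\Z)$. It vanishes when the $m_i$ are pairwise coprime, and $N_r(A)$ is then the invariant of $A$ itself.

The answer involves the familiar series
\[
DG_2=\sum_{k\ge1}k\,\sigma_1(k)\,q^k,\qquad \Delta=q\prod_{k\ge1}(1-q^k)^{24},
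\]
together with
\begin{equation}\label{Psi}
\Psi(y,q)=\sum_{k,l\ge1}k^3\left(\frac{y^{l/2}-y^{-l/2}}{y^{1/2}-y^{-1/2}}\right)^{2}q^{kl},
\qquad
P_d=\prod_{j=1}^{d-1}\Psi\big(e^{2\pi ij/d},q\big)^{1/2}.
\end{equation}
The square roots are chosen so that $P_d=q^{(d-1)/2}(1+\cdots)$, and $P_1=1$.

\begin{theorem}\label{main}
Let $A$ be an $F$-primitive class with $d=A\cdot F>0$. For every $r\ge0$, the invariant $N_r(A)$ is the coefficient of $q^{A^2/2}$ in
\begin{equation}\label{formula}
d^{\,h}\ \frac{(DG_2)^r}{\Delta^{n/2}}\ P_d^{\,n+2h-2}\ \prod_{i=1}^{\nu}\frac{P_d}{P_{d/m_i}} .
\end{equation}
\end{theorem}

For $E(n)$ this reads $(DG_2)^r\Delta^{-n/2}P_d^{\,n-2}$. Setting $d=1$ gives Lee's formula, and setting $n=2$ gives the formula of Bryan and Leung. The series $P_d^2$ is a modular form of weight $4(d-1)$ for $\Gamma_0(d)$.

G\"ottsche's formula contains two universal series $B_1$ and $B_2$, defined by recursion and not by modular forms \cite{G,BD}. On elliptic surfaces only $B_2$ occurs. Theorem \ref{main} shows that it arises from the modular forms $P_d^2$ as the level $d$ tends to infinity.

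\begin{cor}\label{B2}
$\displaystyle \log B_2(q)=\frac12\int_0^1\log\frac{\Psi(e^{2\pi ix},q)}{q}\,dx$.
\end{cor}

Expanding gives $B_2=1+5q+2q^2+35q^3-140q^4+\cdots$, as in \cite{G}.

\medskip

The idea of the proof is to cut $X$ along tori that $A$ meets once, instead of along fibers, which it meets $d$ times. Such tori appear as multiple fibers of the pieces. The pieces are rational surfaces, where the count is known, and one free quotient of a product $C\times E$. On that quotient the count becomes an intersection number on the Jacobian of $C$, with one factor $\Psi$ for each eigenvalue of an automorphism of $C$.

The use of monodromy to simplify a class comes from \cite{BL1}. Cutting a K3 surface into two rational surfaces is used in \cite{MPT}. Proposition \ref{cyclic} is a floor decomposition in the sense of \cite{BM}; Blomme \cite{B} applied such decompositions to bielliptic surfaces, which are quotients of the same kind. The shape of $P_d$ was suggested by the equilibria of the elliptic Calogero-Moser system that occur in \cite{D,HL}, although the proof does not use them. We do not treat classes that are not $F$-primitive, surfaces with $\chi(\OO)\le1$, or surfaces of general type.

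\medskip

Section 1 relates the family invariants to holomorphic families of twisted elliptic surfaces. It also shows that $N_r(A)$ depends on $A$ only through $d$ and $A^2$. Section 2 counts curves on quotients of $C\times E$. Section 3 glues these quotients to rational surfaces. Section 4 completes the proof and gives examples. The appendix compares the result with G\"ottsche's formula and proves Corollary \ref{B2}.

\section{Families of twisted elliptic surfaces}

We first recall what is needed from \cite{L1}. A form $\alpha\in\HH$ defines an endomorphism $K_\alpha$ by $\langle u,K_\alpha v\rangle=\alpha(u,v)$. It satisfies $K_\alpha^2=-|\alpha|^2$, and it determines an almost complex structure
\[
J_\alpha=J-2K_\alpha+O(|\alpha|^2).
\]
The family invariants count pairs $(f,\alpha)$ in which $f$ is a $J_\alpha$-holomorphic stable map, using the virtual cycle of \cite{LT}. We orient $\HH$ by identifying it with $H^{0,2}(X)$. For $A\cdot F>0$ the invariants are defined and are unchanged by deformations of $X$ \cite[Proposition 4.5]{L1}. If $A$ has type $(1,1)$, then $f$ is $J$-holomorphic and $\alpha$ vanishes along its image \cite[Theorem 2.4]{L1}. Canonical divisors of $X$ lie in fibers, so $\alpha=0$ in that case.

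\begin{defn}
Let $A$ have type $(1,1)$ for $J$. Let $J_s$, with $s$ near $0\in\C^{p_g}$, be the complex structures of a holomorphic deformation of $J=J_0$. Extend each $\alpha\in\HH$ smoothly to forms $\alpha_s$ in the corresponding spaces $\HH_s$. The family is \emph{transverse to $A$} if the pairing
\[
Q(\alpha,u)=-\partial_u\big|_{s=0}\int_A\alpha_s,\qquad \alpha\in\HH,\quad u\in\C^{p_g},
\]
is nondegenerate.
\end{defn}

In a transverse family, $A$ has type $(1,1)$ only at $s=0$. The moduli space of pairs $(f,s)$ over a small ball is therefore compact, and it defines invariants as in \cite{BL1}.

\begin{lemma}\label{compare}
If $A\cdot F>0$, the invariants of any family transverse to $A$ equal $GW^{\HH}(X,A)$.
\end{lemma}

\begin{proof}
Identify $\C^{p_g}$ with $\HH$ so that $Q$ becomes the $L^2$ inner product. This respects orientations, because the $(0,2)$ part of $A$ varies holomorphically with $s$. We now have two families over a small ball in $\HH$: Lee's family $J^0_\alpha$ and the given family $J^1_\alpha$. Join them by families $J^\tau_\alpha$, $0\le \tau\le1$, with $J^\tau_0=J$ and with derivative $(1-\tau)\dot J^0+\tau\dot J^1$ at the origin. On a small ball these are all tamed by the K\"ahler form. By cobordism invariance, it suffices to show that there are no $J^\tau_\alpha$-holomorphic maps in class $A$ for small $\alpha\neq0$.

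Suppose that $f_i$ are such maps for the parameters $(\tau_i,t_i\alpha_i)$, where $\|\alpha_i\|=1$ and $t_i\to0$. After passing to a subsequence, $\tau_i\to\tau$, $\alpha_i\to\alpha$, and $f_i$ converges to a $J$-holomorphic stable map $f$. Since $A$ has type $(1,1)$, we have $\int f_i^*\alpha_i=0$. Also $\alpha_i(v,Jv)=0$ for every vector $v$. Dividing by $t_i$ and taking the limit gives
\begin{equation}\label{limit}
0=(1-\tau)\int_f\alpha(v,\dot J^0_\alpha v)+\tau\int_f\alpha(v,\dot J^1_\alpha v),
\end{equation}
where $v$ is a unit tangent vector to the curve and the integrals are with respect to area.

The first integrand is $-2\langle v,K_\alpha^2v\rangle=2|\alpha|^2$. Its integral is positive, since $f$ does not lie in a canonical divisor. Differentiating $\alpha_s(v,J_sv)=0$ shows that the second integral is $Q(\alpha,\alpha)=1$. This contradicts (\ref{limit}).
\end{proof}

Transverse families are easy to construct. Over an annulus of smooth fibers, let $w$ be a flat fiber coordinate. A holomorphic 2-form there has the form $\Omega=\phi\wedge dw$, where $\phi$ is a holomorphic 1-form on the annulus. Cut $X$ over the core circle $c$ and reglue by $w\mapsto w+\psi$, with $\psi$ holomorphic on the annulus. We call this a \emph{twist}. The form $\Omega$ survives as a holomorphic form $\Omega_\psi$.

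Identify the two surfaces smoothly by $w\mapsto w+\chi\psi$, where $\chi$ is a cutoff function going from $0$ to $1$ across the annulus. Then $\Omega_\psi-\Omega=\pm\psi\,\phi\wedge d\chi$ is pulled back from the base. Hence
\begin{equation}\label{period}
\int_A\Omega_\psi=\int_A\Omega\ \pm\ (A\cdot F)\oint_c\psi\,\phi .
\end{equation}
Take for $c$ a small circle around a regular value and let $\psi$ range over Laurent polynomials. The last integral then realizes every linear functional on $H^{2,0}(X)$. So any class with $A\cdot F>0$ has type $(1,1)$ on some twist of $X$, and that twist lies in a family transverse to $A$.

\begin{prop}\label{monodromy}
For $F$-primitive $A$, the number $N_r(A)$ depends only on $r$, $d$, $A^2$ and $(n,h,m_1,\dots,m_\nu)$.
\end{prop}

\begin{proof}
Minimal elliptic surfaces with the same $n>0$, $h$ and $m_i$ are deformation equivalent \cite[Chapter I, \S7]{FM}, so we may fix $X$. Let $L=H_2(X,\Z)/\mathrm{Tors}$. By L\"onne's theorem \cite{Lo1,Lo2}, the monodromies of deformations of $X$ generate the group of isometries of $L$ that fix $K$ and have real spinor norm one. It suffices to show that this group acts transitively on the $F$-primitive classes with given $d$ and square.

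Let $f\in L$ be the primitive class on the ray of $F$. Choose $z$ with $z\cdot f=1$, and write $L=\langle f,z\rangle\oplus\Lambda$. The lattice $\Lambda$ is even and unimodular, and it contains two orthogonal hyperbolic planes. Write $A=ez+\lambda+mf$, where $e=A\cdot f$ and $\lambda\in\Lambda$. Then $\lambda$ is primitive modulo $e$, and $A^2=e^2z^2+2em+\lambda^2$.

The monodromy group contains the Eichler transvections fixing $f$, since they are unipotent. Those along $f$ replace $\lambda$ by $\lambda+ev$ for any $v\in\Lambda$, so we can make $\lambda$ primitive. Those of $\Lambda$ act transitively on primitive vectors of given square \cite[Proposition 3.3]{GHS}. So we can arrange that $\lambda=u+cu'$, where $u,u'$ is the standard basis of a fixed hyperbolic plane. Adding multiples of $eu'$ changes $c$ arbitrarily within its class modulo $e$. That class is determined by $A^2$, and then $m$ is determined as well.
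\end{proof}

Fix a positive integer $d$ divisible by all the $m_i$. We collect the invariants in the series
\[
Z_r(q)=\sum N_r(A)\,q^{A^2/2},
\]
with one $F$-primitive class of fiber degree $d$ for each value of $A^2$. Later arguments determine $Z_r$ up to a constant. The constant will be fixed by counting smooth curves.

\begin{lemma}\label{smooth}
For each such $d$ there is an $r\ge0$ for which the coefficient of $q^{\,r+K\cdot A/2-p_g}$ in $Z_r$ is $d^h$.
\end{lemma}

\begin{proof}
This coefficient is $N_r(A)$ for a class $A$ whose arithmetic genus is the genus (\ref{genus}). Deform $X$ so that the multiple fibers have smooth reduction and the other fibers are integral.

If $d=1$ there are no multiple fibers. We may assume that $X$ has a section $S$, and we take $A=[S]$ and $r=0$. The only stable map is $S$ itself. Its normal bundle has $H^0=0$ and $H^1\cong H^2(\OO_X)$. So $S$ is a regular point of the moduli space of a transverse family, and it counts $+1$.

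Now let $d\ge2$. Choose an $F$-primitive class $A_0$ of fiber degree $d$, and twist $X$ so that $A_0$ has type $(1,1)$. It is relatively ample. Let $A=A_0+mF+\tau$, with $m\gg0$ and $\tau$ torsion. Line bundles in class $A$ are ample and have no higher cohomology, and their sections restrict onto the sections over each reduced fiber. So a general divisor in class $A$ is smooth and connected. (A base point can occur only on a reduced multiple fiber where $A$ has degree one, and the general divisor is transverse to that fiber.)

These divisors form a projective bundle $\PP(\mathcal E)$ over a translate of $\mathrm{Pic}^0(X)=\mathrm{Jac}(B)$. Its dimension is $r=(A^2-K\cdot A)/2+p_g$. The class of a Poincar\'e bundle is $A+\xi$ with $\xi^2=-2F\theta$, where $\theta$ is the theta class. Grothendieck-Riemann-Roch gives $\mathrm{ch}\,\mathcal E=\chi(A)-d\theta$. So the number of divisors through $r$ general points is
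\[
\int_{\mathrm{Jac}(B)}c(\mathcal E)^{-1}=\int_{\mathrm{Jac}(B)}e^{d\theta}=d^h .
\]
They are smooth and are cut out transversely. For each of them, $D$ say, the vanishing of higher cohomology gives $H^1(D,\OO_D(D))\cong H^2(\OO_X)$. Hence each is a regular point of the moduli space of a transverse family, and it counts $+1$.
\end{proof}

\section{Curves on quotients of $C\times E$}

This section concerns ordinary GW invariants. We write $Z\doteq Z'$ when two series agree up to a nonzero constant factor.

We use the symplectic sum formula \cite{LR,IP,Li}. Let $W$ be the sum of $W_1$ and $W_2$ along a surface $V$, which may be disconnected. The formula computes the total GW invariant of all classes in $W$ that have a given image in $H_2(W_1\cup_VW_2)$. It is a sum over the ways to split a connected curve into components in $W_1$ and $W_2$ with matching contact orders. A splitting contributes the product of the relative invariants of its components, paired by the diagonal of $V$ at each contact point. This is multiplied by the contact orders and divided by the number of automorphisms of the splitting. Self-intersection numbers add under the sum.

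\medskip

Fix an elliptic curve $E$ and a positive integer $d$, and put $\zeta=e^{2\pi i/d}$.

\begin{defn}
A \emph{configuration} is a list $\ba=(a_1,\dots,a_\ell)$ of $d$-torsion points of $E$ with sum zero, in which $a_1$ and $a_2$ have order exactly $d$. We write $o_i$ for the order of $a_i$.
\end{defn}

Let $G\subset E$ be the group generated by the $a_i$. Let $C\to\PP^1$ be a connected $G$-cover with local monodromies $a_1,\dots,a_\ell$, and put
\[
Y=Y_\ba=(C\times E)/G .
\]
The action is free, and $Y\to\PP^1$ is an elliptic surface with $p_g=0$ and $b_1=b_2=2$. Over the $i$-th branch point it has a fiber $o_iT_i$, where $T_i=E/\langle a_i\rangle$. When $o_i=d$, a neighborhood of $T_i$ is
\begin{equation}\label{nbhd}
\big(\{|x|<1\}\times E\big)\big/\big\langle (x,w)\mapsto(\zeta x,\,w+a_i)\big\rangle .
\end{equation}

There are classes $\beta\in H_2(Y,\Z)$ with $\beta\cdot F=d$. To see this, note that the complement of tubular neighborhoods of the $T_i$ is diffeomorphic to $\Sigma\times E$, where $\Sigma$ is a sphere with $\ell$ holes. Let $\mu_i$ be the meridian of $T_i$. The class $\sum(d/o_i)\mu_i$ projects to $d\,\partial\Sigma=0$ in $H_1(\Sigma)$, so it lies in $H_1(E)$. It dies in $Y$, and $H_1(E)$ injects into $H_1(Y)$. So it bounds in $\Sigma\times E$, and adding meridian discs produces $\beta$.

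Such a class meets each $T_i$ with $o_i=d$ once. It is unique up to torsion and multiples of $T_1$, so there are finitely many with a given square. Define
\[
Z_\ba(q)=\sum_{\beta\cdot F=d}GW(Y,\beta)(\pt)\ q^{\beta^2/2},
\]
where the genus is determined by the dimension.

\begin{lemma}\label{relative}
Let $V$ be a disjoint union of smooth elliptic curves of square zero in a K\"ahler surface $W$. Let $\beta$ be a class that meets each of them once.
\begin{enumerate}
\item[(a)] The invariant of $\beta$ relative to $V$, with point constraints off $V$ and no condition on the contact points, equals the absolute invariant.
\item[(b)] Let $W=Y$ and let $V$ be a union of curves $T_i$ that includes $T_1$. The relative invariant with no constraints vanishes. The relative invariant whose only constraint is a fixed contact point on $T_1$ equals $GW(Y,\beta)(\pt)$.
\end{enumerate}
\end{lemma}

\begin{proof}
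Write $W$ as the sum of $W$ and one copy of $T\times S^2$ for each component $T$ of $V$. In $T\times S^2$, the relative moduli space in genus $g$ and class $[S^2]+m[T]$ has complex dimension $g+1$. If there is no interior constraint, it contributes only for $g=0$ and with the contact point fixed. Then $m=0$ and the count is $1$. This proves (a).

For (b), the group $E$ acts on the relative moduli space of $Y$ and moves the contact point on $T_1$, so it acts with finite stabilizers. The virtual class is pulled back from the quotient, and so the invariant with no constraints is zero. Now compute $GW(Y,\beta)(\pt)$ with the point in $T_1\times S^2$. Terms in which the contact point is fixed on that side are multiplied by the invariant just shown to vanish. In the remaining term the curve in $T_1\times S^2$ is the sphere through the point, and the contact point is fixed on the side of $Y$.
\end{proof}

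\begin{prop}\label{double}
For $\ba'=(a_2,\dots,a_\ell,-a_2,\dots,-a_\ell)$, suitably reordered, we have $Z_{\ba'}=Z_\ba^2$.
\end{prop}

\begin{proof}
The surface $Y_{\ba'}$ is the sum of $Y_\ba$ and $Y_{-\ba}\cong Y_\ba$ along the two copies of $T_1$. There is a single contact point. Odd classes in the diagonal contribute nothing, by parity, so the diagonal may be replaced by $1\otimes\pt+\pt\otimes1$. Put the point constraint in the first piece. By Lemma \ref{relative}, the first term gives $Z_\ba\cdot Z_{-\ba}$ and the second vanishes.
\end{proof}

The next proposition is the main computation.

\begin{prop}\label{cyclic}
If all the $a_i$ are multiples of $a_1$, then
\begin{equation}\label{Za}
Z_\ba\ \doteq\ P_d^{-2}\prod_{i=1}^{\ell}\frac{P_d}{P_{d/o_i}} .
\end{equation}
\end{prop}

\begin{proof}
Here $G$ is cyclic of order $d$, and $Y\to E/G$ is a flat bundle with fiber $C$. For a suitable basis of $H_1(E/G)$, its monodromies are the identity and a generator $\sigma$ of $G$. So $Y$ is the sum of two copies of $C\times\PP^1$ along $C\times\{0,\infty\}$, with one of the two identifications twisted by $\sigma$.

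A class with $\beta\cdot F=d$ is numerically $[C]+mT_1$, where $m=\beta\cdot[C]=\beta^2/2$. In each splitting, exactly one component has degree one over $C$. We call it the \emph{floor}. The other components have degree zero over $C$. Let $\gamma$ be the genus of $C$.

\smallskip
\emph{Components of degree zero.} Such a component has some genus $g'$ and $b\ge2$ contact points. Its moduli space has dimension $g'-1+b$, and its evaluation map factors through the small diagonal $C\subset C^b$. A point constraint lowers the dimension by one and fixes the point of $C$. So these components contribute only when $g'=0$ and $b=2$. They are then $k$-fold covers of a fiber $\PP^1$, totally ramified at both ends. We call them \emph{tubes}. A tube with no point constraint contributes $1/k$ times the diagonal of $C\times C$.

\smallskip
\emph{The floor.} Suppose that the floor has genus $g'\ge\gamma$ and $b$ contact points. Let $\mu_1,\dots,\mu_b$ be the contact orders, counted with opposite signs at the two ends, so that $\sum\mu_i=0$. The moduli space has dimension $g'+1-2\gamma+b$, or one less if the floor carries the point constraint.

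Deform $C\times\PP^1$ to $\PP(M\oplus\OO)$, for a general line bundle $M$ of degree zero. The component of the domain that maps isomorphically to $C$ defines a meromorphic section of $M$, and all other components have balanced contacts over single points of $C$. So the evaluation map has image in
\[
W_M=\Big\{(p_1,\dots,p_b)\in C^b\ \Big|\ \OO\big(\textstyle\sum\mu_ip_i\big)\cong M\Big\}.
\]
This is a general fiber of the Abel map $C^b\to\mathrm{Jac}(C)$. It is therefore empty or smooth of dimension $b-\gamma$. Comparing dimensions, the floor contributes only if it carries the point constraint and $g'=\gamma$.

In that case it contributes the class $[W_M]$. Indeed, at a general point of any component of $W_M$, the $p_i$ differ from each other and from the projection of the constraint point. Over such a point there is exactly one stable map, namely the graph of the section of $M$ with divisor $\sum\mu_ip_i$ through the constraint point. Its logarithmic normal bundle is trivial. Its obstruction space is the cokernel of the differential $\bigoplus T_{p_i}C\to H^1(\OO_C)$ of the Abel map, which is zero.

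\smallskip
\emph{Gluing.} Since the whole curve is connected, the tubes form chains that begin and end on the floor. A chain of degree $k$ that leaves the floor at $p$ and winds $l\ge1$ times around the base returns at $\sigma^lp$. It has $2l$ contact points and $2l-1$ tubes, so its weight is $k^{2l}/k^{2l-1}=k$. It adds $kl$ to $m$.

Suppose that there are $e$ chains, with data $(k_i,l_i)$. The matching conditions pull $[W_M]$ back to the class of a fiber of
\[
\Phi:C^e\to\mathrm{Jac}(C),\qquad (p_1,\dots,p_e)\mapsto\sum_ik_i\,(p_i-\sigma^{l_i}p_i).
\]
The integral of this class is zero unless $e=\gamma$, and it is then $\deg\Phi$. Automorphisms of the splitting permute chains with equal data. Hence
\begin{equation}\label{chains}
Z_\ba=\frac1{\gamma!}\sum_{(k_i,l_i)}\deg\Phi\ \prod_{i=1}^{\gamma}k_i\,q^{k_il_i}.
\end{equation}

Identify $H_*(\mathrm{Jac}(C),\mathbb R)$, with its Pontryagin product, with $\Lambda^*H_1(C,\mathbb R)$. Split the tangent space of the Jacobian into orthogonal complex lines on which $\sigma$ acts by scalars $y_1,\dots,y_\gamma$. The class of the Abel-Jacobi curve is then $\vartheta_1+\dots+\vartheta_\gamma$, where $\vartheta_j$ is a bivector in the $j$-th line. By Poincar\'e's formula, $\vartheta_1\wedge\dots\wedge\vartheta_\gamma$ is the fundamental class.

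The endomorphism $k(1-\sigma^l)$ multiplies $\vartheta_j$ by $k^2|1-y_j^l|^2$. The class $\Phi_*[C^\gamma]$ is the product of the images of the $\gamma$ factors. So (\ref{chains}) is the coefficient of the fundamental class in
\[
\frac1{\gamma!}\Big(\sum_{j=1}^\gamma\sum_{k,l\ge1}k^3\,|1-y_j^l|^2\,q^{kl}\ \vartheta_j\Big)^{\gamma},
\]
that is,
\[
Z_\ba=\prod_{j=1}^{\gamma}|1-y_j|^2\ \Psi(y_j,q).
\]

No $y_j$ equals $1$, because $C/G=\PP^1$. The numbers $y_j$ and $\bar y_j$ together are the eigenvalues of $\sigma$ on $H^1(C,\C)$. A $d$-th root of unity $y\ne1$ occurs there with multiplicity $-2+\#\{i\,|\,y^{d/o_i}\ne1\}$, by the Euler characteristic of the corresponding local system on $\PP^1$. Since $\Psi(\bar y,q)=\Psi(y,q)$, this gives (\ref{Za}).
\end{proof}

\section{A sum formula for the family GW-invariants}

We now build $X$ from $Y_\ba$ and $n$ rational surfaces.

For $a\in E$ of order $d$, let $R(a)$ be the minimal resolution of the quotient of $\PP^1\times E$ by the dihedral group generated by
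\[
(y,w)\mapsto(\zeta^{-1}y,\,w+a),\qquad (y,w)\mapsto(y^{-1},-w).
\]
It is an elliptic surface over $\PP^1$ with two fibers of type $I_0^*$, and with a fiber $dT'$ over $y=0$, where $T'=E/\langle a\rangle$. The canonical bundle formula gives $K=-T'$. So $R(a)$ is a rational surface with $K^2=0$.

Choose an exceptional curve $S\subset R(a)$. There is a deformation of $R(a)$ to a general rational elliptic surface, and it takes the classes of $T'$ and $S$ to those of a fiber and a section. The formula of Bryan and Leung for that surface \cite[Theorem 1.2]{BL1} therefore gives
\begin{equation}\label{cap}
\sum_kGW_r\big(R(a),S+kT'\big)(\pt^r)\ q^{(S+kT')^2/2}=(DG_2)^r\,\Delta^{-1/2}.
\end{equation}

Now take a configuration of the form
\begin{equation}\label{config}
\ba=(a_1,\dots,a_n,\ \ a_{n+1},-a_{n+1},\dots,a_{n+h},-a_{n+h},\ \ a'_1,\dots,a'_\nu),
\end{equation}
where every $a_i$ has order $d$ and $a'_i$ has order $m_i$. We make $n+h$ gluings. For $i\le n$, glue $Y_\ba$ to $R_i=R(a_i)$ along the curves $E/\langle a_i\rangle$. For $i>n$, glue the two fibers of $Y_\ba$ that belong to $a_i$ and $-a_i$. In the coordinates (\ref{nbhd}), the $i$-th neck is formed by identifying
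\[
(x,w)\ \sim\ (y,\,w+s_i)\qquad\text{when } xy=t .
\]
Here $t\neq0$ is small, $s_1=0$, and the parameter $s=(s_2,\dots,s_{n+h})$ ranges over the compact torus
\[
\mathcal P=E^{\,n+h-1}=E^{\,p_g}.
\]

The result $X_s$ is a minimal elliptic surface over a curve $B$ of genus $h$. It has $2n$ fibers of type $I_0^*$, so $\chi(\OO)=n$. Its multiple fibers have multiplicities $m_1,\dots,m_\nu$. Thus $X_s$ is a deformation of $X$. The flat area form of $E$ is preserved by all the identifications. Adding a form from the base, and modifying the sum near the exceptional curves, gives K\"ahler forms for which the $X_s$ are a family of symplectic sums.

\begin{lemma}\label{unique}
Let $A\cdot F>0$. There is exactly one point of the universal cover $\C^{p_g}$ of $\mathcal P$ at which $A$ has type $(1,1)$, and the family is transverse to $A$ there.
\end{lemma}

\begin{proof}
The signs in the maps $w\mapsto\pm w+\text{const}$ define a double cover $H\to B$, branched under the $2n$ fibers of type $I_0^*$. Each anti-invariant holomorphic 1-form $\phi$ on $H$ gives a holomorphic 2-form $\phi\wedge dw$ on $X_s$. These $\phi$ form a space of dimension $n+h-1=p_g$, so we obtain all the holomorphic 2-forms.

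Let $c_i\subset B$ be the core circle of the $i$-th neck, and lift the $c_i$ to one sheet of $H$. Changing $s_i$ is a twist. By (\ref{period}), it suffices to show that the periods of $\phi$ over $c_2,\dots,c_{n+h}$ determine $\phi$. Suppose that they vanish. Then so does the period over $c_1$, since $c_1+\dots+c_n$ bounds. By anti-invariance, the periods over the other lifts vanish too. All these lifts together cut $H$ into planar pieces, so they include a full system of $a$-cycles. Hence $\phi=0$.
\end{proof}

\begin{prop}\label{sum}
For the configuration (\ref{config}) there is a constant $c>0$, independent of $r$, such that
\[
Z_r=c\ (DG_2)^r\,\Delta^{-n/2}\,Z_\ba .
\]
\end{prop}

\begin{proof}
Let $X^0$ be the singular surface obtained by collapsing the necks. Let $\A\subset H_2(X_s,\Z)$ be the set of classes whose image in $H_2(X^0)$ has the form
\begin{equation}\label{split}
\beta+\sum_{i=1}^n(S_i+k_iT'_i),\qquad \beta\in H_2(Y_\ba),\quad \beta\cdot F=d,\quad k_i\in\Z .
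\end{equation}
This set is nonempty, because each summand meets each of its gluing tori once. By the Mayer-Vietoris sequence, every splitting of a class in $\A$ has the form (\ref{split}). We compute the generating series of the invariants of the family over $\mathcal P$, summed over $\A$, in two ways. The $r$ points are placed in $R_1$.

\smallskip
\emph{Smooth fibers.} Push $T_1$ off itself to get a torus $T\subset X_s$. Every $A\in\A$ has $A\cdot F=d$ and $A\cdot T=1$, while $T\cdot F=0$. So $A$ is $F$-primitive. The set $\A$ is preserved by adding $T$, which raises $A^2/2$ by one. It is also preserved by adding torsion classes, since these are combinations of $F$ and the reduced multiple fibers \cite{FM} and so come from $Y_\ba$.

The kernel of $H_2(X_s)\to H_2(X^0)$ is generated by rim tori, that is, by the circle bundles in the necks over loops in the gluing tori. A loop in the $i$-th factor of $\mathcal P$ acts on $\A$ by adding the rim torus over its image in $E/\langle a_i\rangle$. The rim tori of the first neck are rational combinations of the others, because $H^1(Y_\ba,\Q)$ maps onto $H^1(T_1,\Q)$. So monodromy produces a subgroup of finite index in the kernel.

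The classes of $\A$ with a given square have only finitely many images in $H_2(X^0)$: move all the $k_i$ into $\beta$, and recall that there are finitely many $\beta$ with a given square. They therefore form a finite number $c'>0$ of monodromy orbits. Adding $T$ shows that $c'$ does not depend on the square.

By Lemma \ref{unique}, each orbit supports curves over exactly one point of $\mathcal P$, and in exactly one class there. By Lemma \ref{compare}, it contributes the family invariant of that class. Adding a torsion class permutes the orbits, so these invariants may be replaced by their averages $N_r(A)$. By Proposition \ref{monodromy}, the total is $c'Z_r$.

\smallskip
\emph{Singular fibers.} Now apply the sum formula, with $s\in\mathcal P$ as a parameter. The pieces do not depend on $s$, and the parameter takes no part in the compactness and gluing arguments. It enters only through the matching conditions. So the formula is the usual one, with the product of the relative moduli spaces multiplied by $\mathcal P$, and with the diagonal of the $i$-th torus replaced by the locus
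\[
\{(x,x',s)\ |\ x'=x+s_i\}.
\]
A neck joining $Y_\ba$ to itself is treated in the same way, after inserting a ruled surface between its two ends.

Every contact order is one. The gluing tori in $Y_\ba$ are numerically equivalent, so a single connected component of the curve in $Y_\ba$ meets all of them. Since the whole curve is connected, its part in each piece is connected.

For $i\ge2$, integration over $s_i$ removes the $i$-th matching condition. It gives a factor $d$, the degree of $E\to E/\langle a_i\rangle$. For $i=1$ we have the diagonal $1\otimes\pt+\pt\otimes1$, the odd terms again vanishing by parity. The term that leaves $Y_\ba$ with no constraint is zero by Lemma \ref{relative}(b). In the other term the contact point is fixed on the side of $Y_\ba$. By Lemma \ref{relative} and (\ref{cap}), the total is
\[
d^{\,n+h-1}\ Z_\ba\cdot(DG_2)^r\Delta^{-1/2}\cdot\big(\Delta^{-1/2}\big)^{n-1}.
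\]
Comparing the two totals proves the proposition.
\end{proof}

\section{Elliptic surfaces with $\chi\ge2$}

It remains to remove the hypothesis in Proposition \ref{cyclic}. This is needed already for $E(3)$ and $d=2$, since three elements of order two in a cyclic group cannot sum to zero.

\begin{prop}\label{general}
Formula (\ref{Za}) holds for every configuration whose entries are nonzero.
\end{prop}

\begin{proof}
If $\ell=2$, Proposition \ref{cyclic} applies. For $\ell\ge3$, regard $\ba$ as a configuration of the form (\ref{config}) with $n=2$ and $h=0$. The resulting elliptic surface has multiple fibers of multiplicities $o_3,\dots,o_\ell$, so it has Kodaira dimension 1. By Propositions \ref{monodromy} and \ref{sum}, the series $Z_\ba$ depends up to a constant factor only on the orders of the entries.

Apply this to the configuration $\ba'$ of Proposition \ref{double}. Its entries have the same orders as those of
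\[
\Big(\tfrac d{o_2}a_1,\ \dots,\ \tfrac d{o_\ell}a_1,\ \ -\tfrac d{o_2}a_1,\ \dots,\ -\tfrac d{o_\ell}a_1\Big),
\]
to which Proposition \ref{cyclic} applies. Hence
\[
Z_\ba^2=Z_{\ba'}\ \doteq\ P_d^{-2}\prod_{i=2}^{\ell}\Big(\frac{P_d}{P_{d/o_i}}\Big)^2
=\Big(P_d^{-2}\prod_{i=1}^{\ell}\frac{P_d}{P_{d/o_i}}\Big)^2,
\]
where the last step uses $o_1=d$. Taking square roots in the field $\C((q^{1/2}))$ gives (\ref{Za}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Each $m_i$ divides $d$, because $F$ is divisible by $m_i$. A configuration of the form (\ref{config}) exists. To find one, choose all the entries except $a_1$ and $a_2$, and then write the required value of $a_1+a_2$ as a sum of two points of order $d$. This is possible by the Chinese remainder theorem, since every vector in $(\Z/p)^2$ is a sum of two nonzero vectors.

The configuration has $n+2h$ entries of order $d$, followed by entries of orders $m_1,\dots,m_\nu$. Proposition \ref{sum} and formula (\ref{Za}), which for $d=1$ is covered by Proposition \ref{cyclic}, give
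\[
Z_r=c\ \frac{(DG_2)^r}{\Delta^{n/2}}\ P_d^{\,n+2h-2}\prod_i\frac{P_d}{P_{d/m_i}},
\]
with $c$ independent of $r$. The leading term on the right is $c\,q^e$, where
\[
e=r-\frac n2+\frac12\Big((n+2h-2)(d-1)+\sum_i\big(d-\tfrac d{m_i}\big)\Big)=r+\frac{K\cdot A}2-p_g .
\]
By Lemma \ref{smooth}, $c=d^h$.
\end{proof}

\medskip
\noindent{\bf Modularity}
\medskip

\noindent
Let $y\ne1$ be a $d$-th root of unity and let $q=e^{2\pi i\tau}$. The Lipschitz summation formula gives
\[
|1-y|^2\,\Psi(y,q)=\frac6{(2\pi i)^4}\sum_{(a,b)\ne(0,0)}\frac{1-y^a}{(a\tau+b)^4}.
\]
The right side is an Eisenstein series of weight 4 for $\Gamma_1(d)$. The group $\Gamma_0(d)$ permutes these series as $y$ varies. So their product, which is $d^2P_d^2$, is a modular form of weight $4(d-1)$ for $\Gamma_0(d)$. The first two cases are
\[
P_2^2=\sum_{l\ \mathrm{odd},\ k\ge1}k^3q^{kl}=\Big(\sum_{k\ \mathrm{odd}}\sigma_1(k)\,q^{k/2}\Big)^2,
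\qquad
P_3=\sum_{3\nmid l,\ k\ge1}k^3q^{kl}.
\]

\begin{ex}
For $d\ge2$, the one-nodal curves on $E(n)$ correspond to the second coefficient of (\ref{formula}). It equals $6r+12n+(n-2)(5d-6)$, and it occurs at $A^2/2=r+(n-2)d/2-n+2$. This is the classical number $3A^2+2K\cdot A+c_2(X)$.
\end{ex}

\begin{ex}
Take $X=E(3)$, $d=2$ and $r=0$. The invariants count bisections of genus one, and their generating series is
\[
P_2\,\Delta^{-3/2}=q^{-1}+40+852\,q+12800\,q^2+\cdots .
\]
The coefficient $852$ belongs to curves with two nodes, which is already outside the ample range. The two-node polynomial of \cite{V} takes the value $851$ here.
\end{ex}

\appendix
\section{Appendix -- Relations with G\"ottsche's formula}

Let $X$ be a surface with $K^2=0$ and $\chi(\OO_X)=n$, and let $A$ be sufficiently very ample relative to $\delta$. G\"ottsche's formula \cite{G}, proved by Tzeng \cite{T}, says that the number of $\delta$-nodal curves in $|A|$ through $r=\dim|A|-\delta$ general points is the coefficient of $q^{(A^2-K\cdot A)/2}$ in
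\begin{equation}\label{GYZ}
B_2^{\,K\cdot A}\ (DG_2)^r\ \frac{D^2G_2}{(\Delta\,D^2G_2)^{n/2}} .
\end{equation}
Here $D^2G_2=\sum k^2\sigma_1(k)q^k=\Psi(1,q)$.

\begin{proof}[Proof of Corollary \ref{B2}]
Fix $\delta_0$, and take $d$ much larger than $\delta_0$. Consider $E(4)$, for which $K=2F$. For each residue of $A^2/2$ modulo $d$, choose an $F$-primitive class $A_0$ of fiber degree $d$. Choose also a deformation of $E(4)$ with integral fibers on which $A_0$ has type $(1,1)$, and let $A=A_0+mF$.

For $m\gg0$, the class $A-K$ has large square and has degree at least $d$ on every curve. By the criterion of Beltrametti and Sommese \cite{BS}, $A$ is $k$-very ample whenever $2k+2\le d$. So for $\delta\le\delta_0$, the stable maps counted by $N_r(A)$ are the normalizations of the $\delta$-nodal curves through the $r$ points, and these curves are irreducible; see \cite[\S5]{KT}. The nodes impose independent conditions on $|A|$, so the obstruction space of each map is $H^2(\OO_X)$. Each map therefore counts $+1$, as in Lemma \ref{smooth}.

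It follows that for $r\gg0$ the first $\delta_0+1$ coefficients of (\ref{formula}) agree with those of $q^{d}$ times (\ref{GYZ}). Cancelling common factors gives
\[
B_2^{\,2d}\ \equiv\ \prod_{y^d=1}\frac{\Psi(y,q)}{q}\pmod{q^{\delta_0+1}} .
\]
The coefficient of $q^i$ in $\log(\Psi(y,q)/q)$ is a Laurent polynomial in $y$ of degree at most $i$. For $i<d$, its average over the $d$-th roots of unity is its average over the unit circle. Taking logarithms, and letting $\delta_0$ grow, proves the corollary.
\end{proof}

On $E(n)$, then, G\"ottsche's formula is obtained from (\ref{formula}) by replacing a sum over the $d$-th roots of unity with an integral. Keeping the sum gives the family invariants for every number of nodes.

\end{document}
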